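\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{claim}{Claim}

\numberwithin{equation}{section}

\newenvironment{enumeratei}{\begin{enumerate}[label=\textup{(\roman*)}, noitemsep, topsep=1.5mm]}{\end{enumerate}}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eul}{\mathrm{e}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{A Local Lemma for positional games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the \emph{Maker--Breaker game} on a family of $n$-element sets, two players take turns claiming points, and Maker wins if he claims a whole set. The Lov\'asz Local Lemma suggests that Breaker wins whenever each point lies in few sets, however large the family is. Beck's Neighborhood Conjecture makes this precise, with ``few'' exponential in $n$. The best general bound known to us is $n/2$, which comes from a pairing strategy. We prove that Breaker wins whenever each point lies in at most $\exp(\sqrt n/4)$ sets and $n$ is large. More generally, let two players write symbols into positions of their own choice. Under the same local condition, the second player can avoid any prescribed family of configurations of size $n$. We also prove that when the players claim the edges of any $d$-regular graph, the second player can secure $d/3-O(\sqrt{d\log d})$ edges at every vertex. This answers a question of Beck, who asked whether the constant in the pairing bound $d/4$ can be improved. The proofs combine Shearer's form of the Local Lemma, the minimax theorem and Doob's maximal inequality.
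\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite set of \emph{positions} and let $S$ be a finite set of at least two \emph{symbols}. A \emph{configuration} of size $n$ is an assignment of symbols to $n$ positions, which form its \emph{support}. A family of configurations has \emph{degree} at most $\Delta$ if every position lies in the supports of at most $\Delta$ of them. By the Lov\'asz Local Lemma \cite{EL75}, if $\eul n\Delta\leq 2^n$, then $V$ can be filled with symbols so that no configuration of the family appears. The size of $V$ plays no role. Does any statement of this kind survive when every other symbol is written by an adversary?

For sequences written from left to right, positive answers come from the study of nonrepetitive games. Pegden \cite{Peg} used a one-sided Local Lemma to show that a player, Ann, can avoid all repetitions of size greater than $1$ over $37$ symbols, whatever her opponent Ben does. Grytczuk, Kozik and Micek \cite{GKM} brought the number of symbols down to $6$ by entropy compression, and Rosenfeld \cite{Ros21} reached the optimal value $4$. The related problem on lists of size $3$, highlighted in \cite{GKM}, has also been solved \cite{Ros26}. All these arguments rely on the fixed order in which the positions are filled. In this paper the players choose the positions freely, which is the classical setting for the problem of a game-theoretic Local Lemma \cite{Beck}.

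The \emph{Maker--Breaker game} is played on a family of $n$-element subsets of $V$. Ben (Maker) and Ann (Breaker) alternately claim free points. Ann wins if in the end she has a point in every set. Erd\H{o}s and Selfridge \cite{ES73} proved that she wins if there are fewer than $2^{n-1}$ sets in total. Beck's \emph{Neighborhood Conjecture} \cite[Open Problem 9.1]{Beck} asks for a local version of this theorem. Its strongest form was refuted by Gebauer \cite{Geb12}, and Ben can win on some families of degree $O(2^n/n)$; see also \cite{GST16}. A weaker form, which these examples leave open, says that for some constant $c>1$ and all large $n$, Ann wins on every family of degree at most $c^n$. Beck obtained exponential bounds under further assumptions, including a bound on the total number of sets. For arbitrary families, the best sufficient condition known to us is $\Delta\leq n/2$, given by the pairing strategy of Hales and Jewett \cite{HJ63}; see \cite{GST16,HKSS}. We show (Theorem~\ref{thm:MB}) that Ann wins whenever
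\begin{equation}\label{eq:condition}
\eul n\Delta\leq \exp\bigl(\sqrt{n/12}\,\bigr).
\end{equation}
Thus sets of size $O(\log^2\Delta)$ suffice, where pairing needs size $2\Delta$. The conjecture predicts $O(\log\Delta)$, and we do not reach that bound.

The \emph{avoidance game} is played on a family of forbidden configurations. Ben and Ann alternately pick an empty position and write a symbol in it, until $V$ is full. Ann wins if no forbidden configuration appears. In this game her own moves can hurt her. For two symbols, an analogue of the Erd\H{o}s--Selfridge theorem was proved by Rahman and Watson \cite{RW22}. We show (Theorem~\ref{thm:avoidance}) that the local condition \eqref{eq:condition} suffices here too. The result on the Maker--Breaker game is a consequence of this one.

The \emph{degree game} is played on a $d$-regular graph. The players alternately claim edges, and Ann wants to own many edges at every vertex. A pairing strategy gives her $\lfloor d/4\rfloor$. Beck \cite{Beck} asked whether $1/4$ can be replaced by a larger constant, for all large $d$ and regardless of the number of vertices. We show (Theorem~\ref{thm:degree}) that every constant below $1/3$ will do.

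There are two ingredients. The first turns a randomized strategy that responds near Ben's last move, and rarely fails at any given place, into a strategy that never fails. It rests on Shearer's criterion \cite{She85}. The idea of fixing random choices one at a time while preserving this criterion is due to Harvey, Srivastava and Vondr\'ak \cite{HSV18}, who used it in an algorithm. The second ingredient is the randomized strategy itself. Answering in a random set through Ben's last point is far too weak, as a given set is then chosen with probability about $1/\Delta$. We show that Ann can spread her answers so that, on average, a set is hit with probability at least of order $1/\log(n\Delta)$ per move that Ben makes in it. For this we pass by the minimax theorem to a Bayesian problem, an approach familiar from the analysis of bandit problems \cite{BDKP15,RV16}.

The degree game needs only the first ingredient, so we begin with it.

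\section{Preliminaries}

In all our games Ben moves first. Each of his moves is followed by a \emph{turn} of Ann, in which she moves unless the board is already full.

Besides the minimax theorem for finite zero-sum games, we use Doob's maximal inequality: if $(\sigma_t)$ is a nonnegative martingale with constant initial value $\sigma_0$, then $\Prob(\max_t\sigma_t\geq\lambda)\leq\sigma_0/\lambda$ for every $\lambda>0$.

The following lemma is the first ingredient mentioned above. The facts about Shearer's polynomials in its proof are standard \cite{She85,SS05}, and we prove them for completeness.

\begin{lemma}
Let $I$ be a finite set, and let each $i\in I$ have a nonempty \emph{scope} $N_i\subseteq V$. Suppose that for every $i$ there are at most $D$ indices $j$, including $j=i$, with $N_i\cap N_j\neq\emptyset$. Suppose that Ann maintains nonnegative weights $p_i$, $i\in I$, which change only in her turns. In each turn she performs a random experiment with finitely many outcomes. The experiment may depend on the whole history, and it determines her move and the new weights $p'_i$. Assume that
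\begin{enumeratei}
\item initially $p_i=1/(4D)$ for all $i$;\label{it:start}
\item in every turn, given the history, $\Ex\,p'_i\leq p_i$ for all $i$;\label{it:fair}
\item in every turn there is a point $v\in V$, determined before the experiment, such that $p'_i=p_i$ whenever $v\notin N_i$.\label{it:local}
\end{enumeratei}
Then Ann can select in each turn an outcome of positive probability so that, however Ben plays, all weights stay below $1$ throughout the game.
\end{lemma}

\begin{proof}
Put $\Gamma_i=\{j\in I: N_i\cap N_j\neq\emptyset\}$. For $J\subseteq I$ let
\[
Z_J(p)=\sum_{A}(-1)^{|A|}\prod_{i\in A}p_i,
\]
where $A$ ranges over the subsets of $J$ whose members have pairwise disjoint scopes. Splitting the sum according to whether $i\in A$, we get
\begin{equation}\label{eq:recursion}
Z_J=Z_{J\setminus\{i\}}-p_i\,Z_{J\setminus\Gamma_i}\qquad\text{for } i\in J.
\end{equation}
Call a nonnegative vector $p$ \emph{safe} if $Z_J(p)>0$ for all $J\subseteq I$. Since $Z_{\{i\}}=1-p_i$, it suffices to show that Ann can keep the weights safe.

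For the initial weights put $x=1/(2D)$. We show by induction on $|J|$ that $Z_J\geq(1-x)Z_{J\setminus\{i\}}>0$ for all $i\in J$, starting from $Z_\emptyset=1$. Removing the other elements of $J\cap\Gamma_i$ one by one and using the induction hypothesis, we get
\[
Z_{J\setminus\{i\}}\geq(1-x)^D Z_{J\setminus\Gamma_i}\geq\tfrac12 Z_{J\setminus\Gamma_i}>0.
\]
By \eqref{eq:recursion} and \ref{it:start}, $Z_J\geq(1-2p_i)Z_{J\setminus\{i\}}=(1-x)Z_{J\setminus\{i\}}$. So the initial weights are safe.

Now consider a turn that starts with a safe vector $p$. Take $v$ from \ref{it:local} and let $K=\{i: v\in N_i\}$. A family of disjoint scopes has at most one index in $K$, so
\[
Z_I=Z_{I\setminus K}-\sum_{i\in K}p_i\,Z_{I\setminus\Gamma_i}.
\]
We have $K\subseteq\Gamma_i$ for all $i\in K$. Hence the values $Z_{I\setminus K}$ and $Z_{I\setminus\Gamma_i}$ in this formula do not involve the weights indexed by $K$. They are positive and do not change during the turn. By \ref{it:fair}, $\Ex\,Z_I(p')\geq Z_I(p)>0$. Ann selects an outcome with $Z_I(p')>0$.

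It remains to check that this $p'$ is safe. By the last formula, $Z_I$ is affine on the segment from $p$ to $p'$, so it is positive on the whole segment. Suppose that the segment contains an unsafe vector, and let $p^*$ be the one closest to $p$. By continuity $Z_J(p^*)\geq0$ for all $J$, with equality for some $J_0$. Then \eqref{eq:recursion} shows that $Z_J(p^*)$ cannot increase when an element is added to $J$. Hence $Z_I(p^*)\leq Z_{J_0}(p^*)=0$, a contradiction.
\end{proof}

\section{The degree game}

\begin{theorem}\label{thm:degree}
In the degree game on any finite $d$-regular graph, $d\geq1$, Ann has a strategy to claim more than
\[
\frac{d-2-\sqrt{2d\ln(4d+4)}}{3}
\]
edges at every vertex.
\end{theorem}

\begin{proof}
When Ben claims an edge, Ann draws one of its two ends uniformly at random. She claims a free edge at that end if there is one, and any free edge otherwise.

For a vertex $z$, let $a_z$ and $b_z$ be the current numbers of edges at $z$ owned by Ann and Ben, respectively. Let $c_z$ be the number of times $z$ has been drawn. The scope of $z$ is the set of edges at $z$, so we may take $D=d+1$. Put $\lambda=\sqrt{2\ln(4D)/d}$, and let the weight of $z$, updated in Ann's turns, be
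\[
p_z=\frac1{4D}\exp\Bigl(\lambda(b_z-2c_z)-\frac{\lambda^2b_z}{2}\Bigr).
\]
After Ben claims an edge, only the weights of its two ends change. For each end, $b_z$ grows by $1$, and $b_z-2c_z$ changes by $+1$ or $-1$ with equal probability. In expectation the weight is therefore multiplied by $\cosh(\lambda)\exp(-\lambda^2/2)\leq1$.

By the Lemma, Ann can keep all weights below $1$. At the end of the game every vertex $z$ then satisfies
\[
b_z-2c_z<\frac{\ln(4D)}{\lambda}+\frac{\lambda d}{2}=\sqrt{2d\ln(4D)}.
\]
Whenever $z$ is drawn, Ann gets an edge at $z$, unless Ben has just taken the last one. This exception occurs at most once, so $c_z\leq a_z+1$. Therefore
\[
d=a_z+b_z<3a_z+2+\sqrt{2d\ln(4D)}.\qedhere
\]
\end{proof}

\section{The avoidance game}

\begin{theorem}\label{thm:avoidance}
Let $n,\Delta$ be positive integers with $\eul n\Delta\leq\exp\bigl(\sqrt{n/12}\,\bigr)$. Then Ann has a winning strategy in the avoidance game on every family of configurations of size $n$ and degree at most $\Delta$.
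\end{theorem}

\begin{proof}
Put $\Lambda=1+\ln(n\Delta)$. The assumption says that
\begin{equation}\label{eq:n}
n\geq12\Lambda^2 .
\end{equation}
In particular $n\geq12$ and $\Lambda\geq2$. We may assume that the family is nonempty. For a forbidden configuration $f$ we write $u\in f$ if the position $u$ lies in the support of $f$. Two distinct positions are \emph{neighbors} if both lie in the support of some forbidden configuration.

We first decide where Ann plays, ignoring the symbols. A \emph{history} is a sequence $h=(v_1,\ldots,v_t)$ of distinct positions with $t$ odd. A \emph{reply} to $h$ is a neighbor of $v_t$ that does not occur in $h$. A \emph{rule} $q$ assigns to every history $h$ a probability distribution $q_h$ on the replies to $h$. If there are no replies, we put $q_h=0$. We write $q_h(f)=\sum_{u\in f}q_h(u)$.

A complete game fills the positions in some order $\pi=(v_1,\ldots,v_{|V|})$, with Ben at the odd places and Ann at the even ones. For an arbitrary ordering $\pi$ of $V$ and a forbidden configuration $f$, define
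\[
X(f,\pi)=\sum_{t\text{ odd}}q_{(v_1,\ldots,v_t)}(f),
\qquad
a(f,\pi)=\bigl|\{t\text{ even}: v_t\in f\}\bigr|.
\]
Thus $X$ is the total probability that the rule aims at $f$, and $a$ is the number of positions of $f$ filled by Ann.

\begin{claim}
There is a rule such that for every forbidden configuration $f$ and every ordering $\pi$ of $V$,
\begin{equation}\label{eq:rule}
\Lambda X(f,\pi)+2a(f,\pi)\geq n-1-\Lambda .
\end{equation}
\end{claim}

\begin{proof}
The rules form a polytope, the left side of \eqref{eq:rule} is an affine function of the rule, and there are finitely many pairs $(f,\pi)$. By the minimax theorem it is enough to prove the following. For every random pair $(F,\pi)$, with an arbitrary joint distribution, there is a rule for which \eqref{eq:rule} holds in expectation. Fix such a random pair and discard the outcomes of probability zero. One may think of $F$ as Ben's secret target.

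Let $\mathcal F_t$ be the $\sigma$-algebra generated by $v_1,\ldots,v_t$, for $0\leq t\leq|V|$. Put
\[
w_t(f)=\Prob(F=f\mid\mathcal F_t),\qquad w_t(u)=\Prob(u\in F\mid\mathcal F_t).
\]
Note that $w_t(F)>0$ for all $t$. Our rule is greedy: at an odd time $t$ it puts all its mass on a reply $u$ with the largest value of $w_t(u)$. On histories of probability zero the rule is arbitrary. Let $M_t$ be this largest value, with $M_t=0$ if there is no reply. Then
\begin{equation}\label{eq:gain}
\Ex\,X(F,\pi)=\sum_{t\text{ odd}}\Ex\,M_t\;\geq\;\Ex\sum_{\substack{t\text{ odd}\\ v_t\in F}}\frac{M_t}{w_t(v_t)} .
\end{equation}
The inequality holds because $M_t$ and $v_t$ are $\mathcal F_t$-measurable, and $w_t(v_t)$ is the conditional probability that $v_t\in F$.

For a position $u$ let $\tau(u)$ be its place in $\pi$. This is a stopping time. For $u\in F$ define
\[
s_t(u)=\frac{w_t(F)}{w_t(u)},\qquad
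R_u=\frac1{s_{\tau(u)}(u)},\qquad
L_u=R_u\cdot\max_{t\leq\tau(u)}s_t(u).
\]
So $s_t(u)\in(0,1]$ is the share of the target in the weight of $u$. The number $L_u$ tells how far this share has fallen from its peak when $u$ is filled. We show that
\begin{equation}\label{eq:moments}
\Ex\sum_{u\in F}R_u\leq n\Delta
\qquad\text{and}\qquad
\Ex\sum_{u\in F}L_u\leq n\Lambda .
\end{equation}

Fix $u$ with $\Prob(u\in F)>0$ and write $\tau=\tau(u)$. Let $\Prob_u$ and $\Ex_u$ denote probability and expectation conditioned on $u\in F$. For each of the at most $\Delta$ configurations $f\ni u$, the sequence
\[
\sigma_t(f)=\Prob_u(F=f\mid\mathcal F_t)=\frac{w_t(f)}{w_t(u)}
\]
is a martingale under $\Prob_u$, with values in $[0,1]$. Moreover $s_t(u)=\sigma_t(F)$. If $Y_f\geq0$ are random variables determined by $v_1,\ldots,v_\tau$, then conditioning on $v_1,\ldots,v_\tau$ gives
\begin{equation}\label{eq:bayes}
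\Ex_u\,\frac{Y_F}{\sigma_\tau(F)}
=\Ex_u\sum_{f\ni u:\ \sigma_\tau(f)>0}Y_f
\;\leq\;\sum_{f\ni u}\Ex_u\,Y_f .
\end{equation}
Taking $Y_f=1$ we get $\Ex_u R_u\leq\Delta$. Next take $Y_f=\max_{t\leq\tau}\sigma_t(f)$. By Doob's inequality,
\[
\Ex_u\,Y_f=\int_0^1\Prob_u(Y_f\geq\lambda)\,d\lambda
\leq\frac1\Delta+\int_{1/\Delta}^1\frac{\sigma_0(f)}{\lambda}\,d\lambda
=\frac1\Delta+\sigma_0(f)\ln\Delta .
\]
Since $\sum_{f\ni u}\sigma_0(f)=1$, inequality \eqref{eq:bayes} yields $\Ex_uL_u\leq1+\ln\Delta\leq\Lambda$. Multiply both bounds by $\Prob(u\in F)$ and sum over $u$. As $\sum_u\Prob(u\in F)=n$, this proves \eqref{eq:moments}.

We return to \eqref{eq:gain}. Let $u_1,\ldots,u_b$ be the positions of $F$ at odd places of $\pi$, in their order of appearance, so that $b=n-a(F,\pi)$. Let $1\leq i<b$ and $t=\tau(u_i)$. The position $u_{i+1}$ is a reply at time $t$. Therefore
\[
\frac{M_t}{w_t(u_i)}\geq\frac{w_t(u_{i+1})}{w_t(u_i)}
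=\frac{s_t(u_i)}{s_t(u_{i+1})}
\geq\frac{R_{u_{i+1}}}{R_{u_i}L_{u_{i+1}}} .
\]
Denote the last fraction by $r_i$. By the inequality between the arithmetic and geometric means, and since $2\sqrt x\geq2+\ln x$ for $x>0$,
\[
\Lambda r_i+\frac{L_{u_{i+1}}}{\Lambda}\geq2\sqrt{\frac{R_{u_{i+1}}}{R_{u_i}}}
\geq2+\ln R_{u_{i+1}}-\ln R_{u_i}.
\]
When we sum over $i$, the logarithms telescope. As every $R_u$ is at least $1$, we obtain
\[
\Lambda\sum_{1\leq i<b}r_i\;\geq\;2(b-1)-\ln\sum_{u\in F}R_u-\frac1\Lambda\sum_{u\in F}L_u .
\]
This also holds for $b\leq1$, when the left side is zero and the right side is negative. Now take expectations. Using \eqref{eq:gain}, \eqref{eq:moments} and the concavity of the logarithm, we get
\[
\Lambda\,\Ex\,X(F,\pi)\geq 2\bigl(n-\Ex\,a(F,\pi)-1\bigr)-\ln(n\Delta)-n
= n-1-\Lambda-2\,\Ex\,a(F,\pi).
\]
This is \eqref{eq:rule} in expectation, as required.
\end{proof}

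Fix a rule $q$ given by the Claim. Ann's randomized strategy is as follows. Let $h$ list the positions filled so far, in order, ending with Ben's last move. If $h$ has a reply, she draws a position according to $q_h$. Otherwise she takes the first empty position in some fixed order of $V$, if there is one. In both cases she writes there a uniformly random symbol, independently of everything else.

We apply the Lemma with $I$ the family of forbidden configurations. The scope $N_f$ consists of the positions of $f$ and all their neighbors. A position of a support and its neighbors number at most $n\Delta$. Hence $|N_f|\leq n^2\Delta$, and every position lies in at most $n\Delta^2$ scopes. So we may take $D=n^3\Delta^3$.

At any moment let $X_f$ be the sum of the values $q_h(f)$ over Ann's turns so far, and let $a_f$ be the number of positions of $f$ that she has filled. If some symbol written by Ann disagrees with $f$, put $p_f=0$. Otherwise put
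\[
p_f=\frac1{4D}\,\exp\Bigl(\frac{X_f}4\Bigr)\Bigl(\frac32\Bigr)^{a_f}.
\]
Condition \ref{it:start} holds. We check \ref{it:fair} and \ref{it:local} for a turn following a history $h$ with last position $v$.

Suppose that $h$ has a reply, and let $x=q_h(f)$. If $v\notin N_f$, then $x=0$ and $p_f$ does not change. In general, Ann plays in $f$ with probability $x$, and then her symbol agrees with $f$ with probability at most $1/2$. Thus
\[
\Ex\,p'_f\leq p_f\,\eul^{x/4}\Bigl(1-x+x\cdot\frac12\cdot\frac32\Bigr)
=p_f\,\eul^{x/4}\Bigl(1-\frac x4\Bigr)\leq p_f .
\]
Suppose next that $h$ has no reply. If the board is full, nothing changes. Otherwise Ann plays in a position $v'$ known before the experiment. Only the weights $p_f$ with $v'\in f$ can change, and for these $\Ex\,p'_f\leq\frac34p_f$. So \ref{it:local} holds with the point $v'$.

By the Lemma, Ann can select her moves so that all weights stay below $1$. Suppose that she does so and that a forbidden configuration $f$ nevertheless appears at the end. All her symbols in $f$ agree with $f$, so $p_f<1$ means that
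\[
\frac{X_f}{4}+a_f\ln\frac32<\ln(4D)=3\Lambda-3+\ln4<3\Lambda-1 .
\]
The final values of $X_f$ and $a_f$ are $X(f,\pi)$ and $a(f,\pi)$, where $\pi$ is the order in which the board was filled. Since $\Lambda\geq2$, we have $4\Lambda\ln\frac32\geq2$. Hence the Claim gives
\[
n-1-\Lambda\leq\Lambda X_f+2a_f\leq4\Lambda\Bigl(\frac{X_f}{4}+a_f\ln\frac32\Bigr)<12\Lambda^2-4\Lambda .
\]
Thus $n<12\Lambda^2$, which contradicts \eqref{eq:n}.
\end{proof}

\section{The Maker--Breaker game}

\begin{theorem}\label{thm:MB}
Let $n,\Delta$ be positive integers with $\eul n\Delta\leq\exp\bigl(\sqrt{n/12}\,\bigr)$. Consider a family of subsets of a finite board, each of size at least $n$, such that every point lies in at most $\Delta$ of them. Then Breaker, moving second, wins the Maker--Breaker game on this family. In particular, for all sufficiently large $n$ she wins whenever $\Delta\leq\exp(\sqrt n/4)$.
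\end{theorem}

\begin{proof}
Shrink every set to exactly $n$ points. Take the symbols $0$ and $1$, and for each set forbid the configuration that assigns $1$ to all its points. Ann simulates the avoidance game on this family. She reads each claim of Ben as writing a $1$, and she claims the position in which her strategy from Theorem~\ref{thm:avoidance} writes. At the end of the simulated game every set contains a $0$. This symbol was written by Ann, so she owns a point of the set. The last statement follows from $1/4<1/\sqrt{12}$.
\end{proof}

The two factors $\Lambda$ in \eqref{eq:n} have different origins. One comes from the term $\ln(4D)$ and corresponds to the logarithm in the ordinary Local Lemma. The other comes from the estimate of $L_u$ in \eqref{eq:moments}. This second factor is what separates Theorem~\ref{thm:MB} from the exponential bound conjectured by Beck.

\end{document}
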